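\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\def\F{\mathbb{F}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\I{\mathcal{I}}
\def\M{\mathcal{M}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}
\newcommand\ft[1]{\widehat{#1}}
\newcommand\Ex{\operatorname{\mathbb{E}}}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Fourier series with a wrong sum]
{Rearranged Fourier series which converge everywhere to a wrong sum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper deals with a question in the uniqueness theory of trigonometric series.
Suppose that the terms of a Fourier series are taken in a different order, and that
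the new series converges at \emph{every} point. Must its sum be the original function?

For functions in $L^2$ the answer is yes. We show that immediately below $L^2$ it is
no. For example, there is a non-negative function, which equals $1$ on most of the
circle and belongs to $L^p$ for all $p<2$, whose Fourier series can be rearranged to
converge to zero at every point. We also construct a single Fourier series whose
rearrangements converge everywhere and take arbitrarily prescribed values, of the first
Baire class, on sets of nearly full measure.

\subsection*{Background}

By the theorems of Cantor and de la Vall\'ee Poussin, a trigonometric series which
converges everywhere to a finite integrable function is the Fourier series of that
function. Menshov showed that convergence almost everywhere is not enough
\cite{bary, zygmund}.

When the assumptions are weakened, uniqueness may be lost for general series and yet
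survive for Fourier series of measures. The first example is due to Piatetski-Shapiro
\cite{piatetski}. He found a compact outside which a non-trivial trigonometric series
converges to zero, although no Fourier--Stieltjes series does so. Lev and Olevskii
established the same phenomenon for coefficients in $\ell_q$, $q>2$, see
\cite{lev, lev-olevskii}. A similar distinction appears in the work of Kozma and
Olevskii \cite{kozma-olevskii}, which is the closest to ours. They constructed a
non-trivial series, with coefficients tending to zero, such that a \emph{subsequence}
of its partial sums tends to zero everywhere. They also proved that such a series is
never the Fourier series of a measure.

The question whether Cantor's theorem holds for \emph{rearranged} series goes back to
Stechkin and Ul'yanov \cite{stechkin-ulyanov}. Uniqueness is known for special classes
of permutations, see Plotnikov \cite{plotnikov}. For Fourier series there is an
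additional reason to expect it. Every partial sum $S$ of the series of a real function
$f$, in any order, satisfies
\[
\int_\T f \, S = \int_\T S^2 .
\]
So if these sums are uniformly bounded on the support of $f$, then $f \in L^2$.
Convergence everywhere provides such a bound on a portion of the support, and in the
natural order the localization principle makes a portion sufficient. This is the
argument used in \cite{kozma-olevskii}. It does not apply to convergence almost
everywhere, where anomalies of rearranged Fourier series in $L^p$, $p<2$, were found by
Olevskii \cite{olevskii:lp, olevskii:book}.

\subsection*{Results}

For a real function $f \in L^1(\T)$, $\T = \R/2\pi\Z$, put $A_0(f;t) = \ft f(0)$ and
\[
A_n(f;t) = \ft f(n) e^{int} + \ft f(-n) e^{-int} = a_n \cos nt + b_n \sin nt,
\quad n \geq 1.
\]
A \emph{rearrangement} of the Fourier series of $f$ is a series
$\sum_{j \geq 0} A_{\sigma(j)}(f;t)$, where $\sigma$ is a permutation of
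$\{0,1,2,\dots\}$. Convergence always refers to the whole sequence of partial sums.

We fix an arbitrary non-decreasing function $\Phi$ on $[0,\infty)$ such that
\[
\Phi(0) = 0, \qquad \Phi(u) = o(u^2) \quad (u \to \infty),
\]
and denote by $\Phi(L)$ the class of real integrable functions with
$\int \Phi(|f|) < \infty$. If $\Phi(u) = u^2/\log(e+u)$, this class is contained in
$L^p$ for every $p<2$. Our main result is the following.

\begin{theorem}
\label{thm:zero}
Let $F$ be a real measurable function on $\T$, and let $\eps>0$. Then there is a
function $f \in \Phi(L)$ such that:
\begin{enumerate}
\item[(i)] $f = F$ outside a set of measure less than $\eps$;
\item[(ii)] a rearrangement of the Fourier series of $f$ converges to zero at every
point of $\T$.
\end{enumerate}
The function $f$ is bounded outside any neighbourhood of the point $0$, and if $F>0$
then $f \geq 0$.
\end{theorem}

The second result is an analogue of Riemann's rearrangement theorem.

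\begin{theorem}
\label{thm:universal}
There exist a function $f \in \Phi(L)$, continuous on $\T \setminus \{0\}$, and
compacts $K_1 \subset K_2 \subset \cdots$ whose union has full measure, with the
following property. Any real function of the first Baire class, which coincides with
$f$ outside one of the sets $K_m$, is the sum at every point of some rearrangement of
the Fourier series of $f$.
\end{theorem}

\begin{remarks}
1. The condition on $\Phi$ is sharp. If $f \in L^2$ then every rearrangement converges
to $f$ in the $L^2$ norm, so a pointwise sum equals $f$ almost everywhere.

2. The exceptional sets cannot be removed. If a rearrangement converges everywhere,
then by Baire's theorem every arc contains a smaller arc on which the partial sums are
uniformly bounded. They tend to $f$ in the sense of distributions, so their limit is
$f$ almost everywhere on the smaller arc. Thus the sum always agrees with $f$ almost
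everywhere on a dense open set.

3. Theorem \ref{thm:zero} shows that the question of Stechkin and Ul'yanov has a
negative answer already for Fourier series of non-negative functions. In particular,
the distinction between general series and Fourier--Stieltjes series does not occur in
this problem. By the Hausdorff--Young inequality the coefficients may belong to
$\ell_q$ for all $q>2$.

4. Theorem \ref{thm:universal} and Lusin's theorem imply that \emph{every} measurable
function coincides, outside a set of arbitrarily small measure, with the sum of an
everywhere convergent rearrangement of one fixed Fourier series.
\end{remarks}

The proofs exploit the failure of localization. We construct a function supported by a
short arc $I$, and small in $\Phi(L)$, whose rearranged partial sums follow a
prescribed course at most points \emph{outside} $I$. The function is a high and narrow
peak, and the difficulty is that even a minute error reproduces this peak far from $I$.
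We therefore need an exact cancellation, and we obtain it from a probabilistic lemma in
Section \ref{sec:prob}. The construction is then repeated on disjoint arcs, so that
each point meets the large partial sums only for a limited time.

Some of our tools are borrowed. Lemma \ref{lemma:runge} extends a device of
\cite{kozma-olevskii}, where a function supported by an arc is given a prescribed
partial sum. The quadratic functions of Section \ref{sec:aux} are the bent functions of
Maiorana and McFarland \cite{mcfarland}. Multiplication by a rapidly oscillating
function of mean zero, which is constant on a large set, is Menshov's method
\cite{bary}. The iteration is modelled on the infinite products in
\cite{kahane-salem, lev}.

\section{Lemmas}

\subsection{Notation}
The Lebesgue measure on a torus is normalized to have total mass $1$, and is denoted by
$|\cdot|$. The letter $I$ stands for an open arc of $\T$. Replacing $\Phi(u)$ by
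$\Phi(u)+u$, we assume that $\Phi(u) \geq u$.

All functions are real, and all sets of frequencies are symmetric. The two frequencies
$\pm m$ are always treated as one item, so an \emph{ordering} of a set of frequencies
means a well-ordering of these pairs. An \emph{enumeration} is an ordering in a
sequence.

Let $A(\T^n)$ be the space of absolutely convergent Fourier series, with the norm
$\|h\|_A = \sum |\ft h(m)|$. For $h \in A(\T^n)$ and $\Lambda \subset \Z^n$ we write
\[
S_\Lambda h(y) = \sum_{m \in \Lambda} \ft h(m) e^{i \langle m, y \rangle}.
\]
The \emph{partial sums} of $h$ with respect to an ordering are the functions
$S_\Lambda h$, where $\Lambda$ is an initial segment, finite or not.

\subsection{Functions supported by an arc}
By the theorems of Weierstrass and Runge, the polynomials in $e^{it}$ are dense in the
space of continuous complex functions on $\T \setminus I$. Multiplying by $e^{iNt}$ and
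taking real parts, we see that
\begin{equation}
\label{eq:runge}
\parbox{0.85\textwidth}{any continuous function can be approximated uniformly on
$\T \setminus I$ by trigonometric polynomials whose spectrum avoids a given finite set.}
\end{equation}

\begin{lemma}
\label{lemma:runge}
Let $Q$ be a trigonometric polynomial with spectrum in a finite set $\Omega$, and let
$q_1, \dots, q_R$ be continuous functions with $Q + \sum q_i = 0$. Given $I$ and
$\eta > 0$, there are a $C^\infty$ function $E$ supported in $I$ and a partition
$\Z = \Omega \cup \Gamma_1 \cup \dots \cup \Gamma_R$ such that
\[
S_\Omega E = Q, \qquad |S_{\Gamma_i} E - q_i| < \eta \quad \text{outside $I$}
\quad (1 \leq i \leq R).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:runge}, for $i<R$ there are polynomials $p_i$ with $|p_i - q_i| < \eta/R$
outside $I$, whose spectra lie in finite sets $\Gamma_i$, disjoint from each other and
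from $\Omega$. A non-zero trigonometric polynomial cannot be orthogonal to all smooth
functions supported in $I$. Hence finitely many Fourier coefficients of such a function
can be prescribed, and we choose $E$ with $S_\Omega E = Q$ and $S_{\Gamma_i} E = p_i$
for $i<R$. Let $\Gamma_R$ consist of all the remaining integers. Outside $I$ we have
$E=0$, so there
\[
S_{\Gamma_R} E = - Q - \sum_{i<R} p_i = q_R + \sum_{i<R} (q_i - p_i). \qedhere
\]
\end{proof}

\subsection{From the torus to the circle}
We shall work with functions $\Psi(x,y)$ on $\T \times \T^n$ and then restrict them to
a curve. For a positive integer $N$ put
\[
y(t) = (Nt, N^2 t, \dots, N^n t), \qquad \iota(m) = m_0 + m_1 N + \dots + m_n N^n .
\]

\begin{lemma}
\label{lemma:transfer}
Let $\Psi \in A(\T \times \T^n)$, and let $\B$ be a finite set such that
$\|\Psi - S_\B \Psi\|_A < \delta$. Put $h(t) = \Psi(t, y(t))$.
\begin{enumerate}
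\item[(i)] If $\iota^{-1}(\Lambda) \cap \B = \M \cap \B$, then
$\|S_\Lambda h - (S_\M \Psi)(t, y(t))\|_{A(\T)} < \delta$.
\item[(ii)] If $N$ is large enough, $\iota$ is one-to-one on $\B$.
\item[(iii)] If $Q \subset \T^n$ is a finite union of boxes, then
$|\{t : y(t) \in Q\}| \to |Q|$ as $N \to \infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the identity
$S_\Lambda h(t) = (S_{\iota^{-1}(\Lambda)} \Psi)(t, y(t))$. For each $m \neq 0$ we have
$\iota(m) \neq 0$ when $N$ is large. This gives (ii), and by Weyl's criterion also
(iii).
\end{proof}

\section{Probabilistic tools}
\label{sec:prob}

\subsection{Paths}
\label{subsec:paths}
Suppose that we are given a function $g \in A(\T)$, a partition
$\Z = \Omega_1 \cup \dots \cup \Omega_J$, a rational number $b \geq 0$, and an integer
$M$ which is a power of $2$. Put $g_j = S_{\Omega_j} g$. By a \emph{path} we mean a
sequence of functions
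\[
H_s = \sum_{j=1}^J \rho_j(s) \, g_j \quad (s = 0, 1, \dots, M),
\qquad \rho_j(0) = 0, \quad \rho_j(M) = -b,
\]
where the other numbers $\rho_j(s)$ are real and arbitrary.

Let $\omega = (\omega_0, \dots, \omega_l)$ be independent random signs, each equal to
$\pm 1$ with probability $\frac12$.

\begin{lemma}
\label{lemma:random}
Let finitely many paths, an arc $I$ and $\eps>0$ be given. Then there are an integer
$l$ and, for each given path $H$, a path $H'$ with $\|H'_s - H_s\|_\infty < \eps$, such
that the following holds. For every $\eta>0$ one can find a $C^\infty$ function $E$
supported in $I$, the same for all the paths, and for each path random sets
\[
\emptyset = \Lambda_0(\omega) \subset \Lambda_1(\omega) \subset \dots \subset
\Lambda_M(\omega) = \Z,
\]
such that at every point outside $I$ the functions
$Y_s(\omega) = S_{\Lambda_s(\omega)} (E - b \, \omega_0 \, g)$ satisfy
\begin{equation}
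\label{eq:random}
\Ex Y_s = 0, \qquad |Y_s(\omega) - \omega_0 H'_s| < \eta \quad \text{for all $\omega$}.
\end{equation}
\end{lemma}

It is essential that the first relation in \eqref{eq:random} is exact, and that $l$
does not depend on $\eta$. The proof occupies the next two subsections. We write
$c = \omega_0$.

\subsection{A random schedule}
For each $j$ we introduce a finite collection of items. Each item has a numerical
value, and is used at exactly one of the times $s = 1, \dots, M$.

Choose a large rational $\lambda$ such that $\gamma = b/\lambda$ is a dyadic rational
in $[0, \frac12]$. For each path choose dyadic rationals $\nu_j(s)$, with
$\sum_{s=1}^M \nu_j(s) = 0$, so that the numbers
\[
\rho'_j(s) = \lambda (1-\gamma^2) \sum_{i \leq s} \nu_j(i) - \frac{bs}{M}
\]
are close to $\rho_j(s)$. They define a path $H'$ with $\|H'_s - H_s\|_\infty < \eps$.
If $\lambda$ is large enough, we may assume that $|\nu_j(s)| \leq 1/(2M)$. Then, for
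each value of $c$,
\[
\mu_{j,c}(s) = \frac1M + (c + \gamma) \, \nu_j(s), \quad 1 \leq s \leq M,
\]
is a probability distribution. Since $(c+\gamma)(1 - \gamma c) = c(1-\gamma^2)$, we
have
\begin{equation}
\label{eq:mu}
(\lambda - bc) \, \mu_{j,c}(s) = \frac{\lambda}{M}
+ c \, \big(\rho'_j(s) - \rho'_j(s-1)\big).
\end{equation}

The $j$-th collection contains one \emph{main item}, of value $\lambda - bc$. It is
used at a random time $\theta_j$, whose distribution given $c$ is $\mu_{j,c}$. Put
\[
\Delta_j(s) = (\lambda - bc) \big( \mu_{j,c}(s) - \1_{\{\theta_j = s\}} \big).
\]
Then $\sum_s \Delta_j(s) = 0$ and $\Ex(\Delta_j(s) \mid c) = 0$. These variables take
finitely many values, all rational. So there are $\kappa>0$ and a power of two $L$,
common to all $j$ and all the paths, such that $\Delta_j(s)/(2\kappa)$ is always an
integer in $[-L, L]$.

The collection also contains three groups of \emph{auxiliary items}: $LM$ items of
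value $\kappa$, $LM$ items of value $-\kappa$, and $M$ items of value $-\lambda/M$. At
time $s$ we use, respectively,
\[
L + \frac{\Delta_j(s)}{2\kappa}, \qquad L - \frac{\Delta_j(s)}{2\kappa}, \qquad 1
\]
items of these groups. To decide which ones, we arrange each group in a cycle and take
its items consecutively, from an independent and uniformly distributed starting point
(this is systematic sampling). The schedule has two properties.

\begin{enumerate}
\item[(a)] Given $c$, each auxiliary item is used at time $s$ with probability exactly
$1/M$. This follows from $\Ex(\Delta_j(s) \mid c) = 0$.
\item[(b)] The total value of the items of the $j$-th collection used up to time $s$ is
always $c \, \rho'_j(s)$. Indeed, the value used at time $s$ is
\[
(\lambda - bc) \1_{\{\theta_j = s\}} + \Delta_j(s) - \lambda/M
= (\lambda - bc) \, \mu_{j,c}(s) - \lambda/M,
\]
and we apply \eqref{eq:mu}.
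\end{enumerate}

All the probabilities involved are dyadic rationals. Hence the schedule for each path
can be realized as a function of $\omega = (c, \omega_1, \dots, \omega_l)$, for some
$l$.

\subsection{Proof of Lemma \ref{lemma:random}}
Let $\eta'>0$ be small. Choose a finite set $\Omega$ with
$\|g - S_\Omega g\|_A < \eta'$, and put $G_j = S_{\Omega \cap \Omega_j} g$. Number all
the auxiliary items by $i = 1, \dots, R$. If the $i$-th item has value $v$ and belongs
to the $j$-th collection, put $q_i = v G_j$. Then $\sum q_i = -\lambda S_\Omega g$, so
Lemma \ref{lemma:runge} applies with $Q = \lambda S_\Omega g$ and with $\eta'$. It
provides the function $E$ and the sets $\Gamma_i$.

Let $\Lambda_s(\omega)$ be the union of the sets $\Omega \cap \Omega_j$ with
$\theta_j \leq s$, and of the sets $\Gamma_i$ of the auxiliary items used up to time
$s$. Then
\[
Y_s = \sum_{j : \, \theta_j \leq s} (\lambda - bc) \, G_j
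+ \sum_{i \text{ used}} \big( S_{\Gamma_i} E - bc \, S_{\Gamma_i} g \big).
\]
By \eqref{eq:mu}, the expectation of the first sum is
$(s/M) \lambda S_\Omega g = (s/M) S_\Omega E$. By (a), the expectation of the second
one is $(s/M) \sum_i S_{\Gamma_i} E$. Thus $\Ex Y_s = (s/M) E$, which vanishes outside
$I$.

By (b), outside $I$ the function $Y_s$ differs from $c \sum \rho'_j(s) G_j$ by at most
$(R + b) \eta'$. The last sum differs from $c H'_s$ by at most
$\eta' \max |\rho'_j(s)|$. It remains to take $\eta'$ small enough. \qed

\section{Auxiliary function construction}
\label{sec:aux}

\subsection{Quadratic phases}
Let $r$ and $l$ be fixed, and let $d$ be large. Denote by $\F$ the field with $D = 2^d$
elements, and by $\chi: \F \to \{\pm 1\}$ a non-trivial additive character. The
characters of $\F^3$ are
\[
\chi_\alpha(z) = \chi(\alpha_0 z_0 + \alpha_1 z_1 + \alpha_2 z_2), \quad \alpha \in \F^3.
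\]
We order $\F$ arbitrarily, and its powers lexicographically. For $a \neq 0$ one has
\begin{equation}
\label{eq:bent}
\frac1D \sum_{\alpha_1, \alpha_2 \in \F} \chi(a \alpha_1 \alpha_2) \,
\chi(\alpha_1 z_1 + \alpha_2 z_2) = \chi(z_1 z_2 / a),
\end{equation}
and \emph{every partial sum of the left side is bounded by $2$}. Indeed, a complete row
$\alpha_1 = \mathrm{const}$ contributes $\chi(z_1 z_2/a)$ if $\alpha_1 = z_2/a$, and
zero otherwise. An incomplete row contributes at most $1$.

Choose an additive subgroup $W \subset \F$ of order $2^r$, and define
\begin{equation}
\label{eq:def-p}
P(z) = \sum_{w \in W} \chi\big(w(z_0 + z_1 z_2)\big).
\end{equation}
This function equals $2^r$ on a set of density $2^{-r}$, and vanishes elsewhere. Let
$\A$ be the set of all $\alpha$ with $\alpha_0 \in W \setminus \{0\}$. Take elements
$a_0 = 1, a_1, \dots, a_l$ of $\F$ which are linearly independent over $\Z_2$, and put
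\[
\omega(\alpha) = \big( \chi(a_i \alpha_1 \alpha_2 / \alpha_0) \big)_{i=0}^{l}
\in \{\pm 1\}^{l+1}, \quad \alpha \in \A.
\]
By \eqref{eq:bent},
\begin{equation}
\label{eq:p-expansion}
P - 1 = \frac1D \sum_{\alpha \in \A} \omega_0(\alpha) \, \chi_\alpha .
\end{equation}

\begin{lemma}
\label{lemma:flat}
Let $e$ be a function on $\{\pm 1\}^{l+1}$ with mean zero, and let $\I$ be an initial
segment of $\A$. Then
\[
\Big| \frac1D \sum_{\alpha \in \I} e(\omega(\alpha)) \, \chi_\alpha \Big|
\leq 2^{r+l+2} \max |e| .
\]
For $e(\omega) = \omega_0$ the right side may be replaced by $2^{r+1}$.
\end{lemma}

\begin{proof}
If $e$ is a product of some of the coordinates $\omega_i$, at least one, then
$e(\omega(\alpha)) = \chi(a \alpha_1 \alpha_2 / \alpha_0)$ with $a \neq 0$. In this
case each value of $\alpha_0$ contributes at most $2$, and the sum is bounded by
$2^{r+1}$. A general $e$ with mean zero is a combination of fewer than $2^{l+1}$ such
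products, with coefficients bounded by $\max |e|$.
\end{proof}

\subsection{Lifting to the torus}
Put $n = 3d$, and identify the additive group $\F^3$ with $\Z_2^n$. For $y \in \T^n$
let $z(y) \in \Z_2^n$ record whether each coordinate of $y$ lies in $[0,\pi)$ or in
$[\pi, 2\pi)$. In this way $P$ and $\chi_\alpha$ become step functions on $\T^n$. To
remove their jumps we use the functions
\[
v(x) = c_n \min \{1, \, n^2 \operatorname{dist}(x, \pi\Z)\}, \qquad
v^*(x) = v(x) \operatorname{sign} (\sin x),
\]
where $c_n = 1 + O(n^{-2})$ is chosen so that $\ft v(0) = 1$. The spectrum of $v$
consists of even integers, and that of $v^*$ of odd ones. The function $1 - v/c_n$ is a
periodic triangle function, whose Fourier coefficients are non-negative and have sum
$1$. Hence
\begin{equation}
\label{eq:v}
\|v\|_A \leq 2c_n, \qquad |\ft v(k)| \leq c_n n^{-2} \quad (k \neq 0), \qquad
\|v^*\|_A = O(n),
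\end{equation}
where the last estimate holds since the derivative of $v^*$ has $L^2$ norm $O(n)$.
Define
\[
U(y) = \prod_{i=1}^n v(y_i), \qquad X_\alpha(y) = \chi_\alpha(z(y)) \, U(y).
\]
We have $0 \leq U \leq c_n^n$, with $U = c_n^n$ outside a finite union of boxes of
measure $O(1/n)$. Also $c_n^n \to 1$, so we may assume that $U \leq 2$. Each $X_\alpha$
is a product of $n$ factors $v(y_i)$ or $v^*(y_i)$. Its spectrum lies in a coset
$C_\alpha$ of $2\Z^n$, and these cosets form a partition of $\Z^n$. Note that $X_0 = U$.

A set of the form $\Gamma \times C_\alpha$, where $\Gamma \subset \Z$, will be called a
\emph{block}.

\begin{lemma}
\label{lemma:block}
If $d$ is large, every block $\Gamma \times C_\alpha$ can be ordered so that the
following holds for all $h \in A(\T)$ with spectrum in $\Gamma$.
\begin{enumerate}
\item[(i)] The partial sums of $h(x) X_\alpha(y)$ are $O(n^2) \|h\|_A$. For $\alpha=0$
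they are bounded by $5 \|h\|_A$.
\item[(ii)] For $\alpha = 0$ the ordering starts with $\Gamma \times \{0\}$, in any
prescribed order. The partial sums which include this set are bounded by
$3|h(x)| + O(n^{-2}) \|h\|_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent each pair $\pm m \in \Z^n$ by the vector whose first non-zero coordinate is
positive. Order these vectors lexicographically, using the order
$0 \prec 1 \prec -1 \prec 2 \prec \cdots$ in each coordinate. Let $m^* \neq 0$ be one
of them, and let $m^*_i$ be its first non-zero coordinate. The frequencies which
precede $\pm m^*$ form the disjoint union of the set
\[
\{m_1 = \dots = m_{i-1} = 0, \ |m_i| < m_i^*\}
\]
and of the sets
\[
\pm \{m_1 = m_1^*, \dots, m_{k-1} = m_{k-1}^*, \ m_k \prec m_k^*\}, \quad i < k \leq n.
\]
Each of them is a product set, and contributes at most
$c_n^{n-1} \max (\|v\|_A, \|v^*\|_A)$ to a partial sum of $X_\alpha$. By \eqref{eq:v},
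these partial sums are $O(n^2)$. For $U$ the first set contributes at most $2c_n^n$,
and each of the others $O(n^{-2})$, because of the factor $\ft v(\pm m_i^*)$. So the
partial sums of $U$ are bounded by $3$.

Now order the pairs $\pm(m_0, m)$ of the block according to $\pm m$, resolving ties
arbitrarily. A partial sum of $h X_\alpha$ is then $h(x)$ times a partial sum of
$X_\alpha$, up to an error $2 \|h\|_A |\ft X_\alpha(m^*)|$, where $m^*$ corresponds to
the first omitted term. Here $|\ft X_\alpha(m^*)| \leq 1$, and
$\ft U(m^*) = O(n^{-2})$ if $m^* \neq 0$. Both claims follow.
\end{proof}

From now on blocks are ordered as in this lemma.

\subsection{The main lemma}
Define
\[
\psi = \frac1D \sum_{\alpha \in \A} X_\alpha, \qquad
\psi_0 = \frac1D \sum_{\alpha_0 = 0} X_\alpha = D \, U \, \1_{\{z_1 = z_2 = 0\}} .
\]
Then $|\psi| \leq 2^r \psi_0$. The function $\psi_0$ is bounded by $2D$, and vanishes
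outside a finite union of boxes of measure $D^{-2}$. Suppose that
$|\varphi(t)| \leq C \psi_0(y(t))$, with $C$ independent of $d$. By Lemma
\ref{lemma:transfer}(iii), for $N \geq N(d)$ we have
\begin{equation}
\label{eq:small}
\int_\T \Phi(2|\varphi|) \leq 2 D^{-2} \, \Phi(4CD),
\end{equation}
and the right side tends to zero as $d \to \infty$.

\begin{lemma}
\label{lemma:main}
In the setting of Section \ref{subsec:paths}, let finitely many paths, an arc $I$, a
positive integer $r$ and $\delta>0$ be given. Then there is a $C^\infty$ function $E$
supported in $I$ such that, for all large $d$, the function
\[
\Psi(x,y) = E(x) \, \psi(y) - b \, g(x) \, U(y) \big(P(y) - 1\big)
\]
has the following property. For each given path $H$, the set
$\Z \times \bigcup_{\alpha \in \A} C_\alpha$, which contains the spectrum of $\Psi$,
can be ordered and divided into $M$ consecutive steps, so that for all $x \notin I$ and
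all $y$:
\begin{enumerate}
\item[(i)] the sum over the first $s$ steps differs from $H_s(x) U(y) (P(y)-1)$ by less
than $\delta$;
\item[(ii)] the sum over any initial segment of the $s$-th step is bounded by
$2^{r+2} |H_s(x) - H_{s-1}(x)| + \delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma:random} with $\eps = 2^{-r-5} \delta$, which determines $l$, and
then with $\eta = 2^{-r-l-6} \delta$. The resulting function $E$ does not depend on
$d$. By \eqref{eq:p-expansion},
\begin{equation}
\label{eq:psi}
\Psi(x,y) = \frac1D \sum_{\alpha \in \A}
\big( E(x) - b \, \omega_0(\alpha) g(x) \big) X_\alpha(y).
\end{equation}
Let the $s$-th step consist of the blocks
\[
\big( \Lambda_s(\omega(\alpha)) \setminus \Lambda_{s-1}(\omega(\alpha)) \big)
\times C_\alpha, \quad \alpha \in \A,
\]
taken in the order of $\A$.

Fix $x \notin I$. By \eqref{eq:random}, the value of $Y_s(\omega)$ at $x$ is
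$\omega_0 H'_s(x) + e_s(\omega)$, where $e_s$ has mean zero and $|e_s| < \eta$. The sum
over the first $s$ steps is
\[
\frac1D \sum_{\alpha \in \A} Y_s(\omega(\alpha)) X_\alpha
= H'_s \, U \, (P-1) + \frac{U}{D} \sum_{\alpha \in \A} e_s(\omega(\alpha)) \chi_\alpha .
\]
By Lemma \ref{lemma:flat} the last term is at most $2^{r+l+3} \eta$. Replacing $H'_s$
by $H_s$ causes an error of at most $2^{r+1} \eps$. This proves (i).

An initial segment of the $s$-th step consists of the complete blocks with $\alpha$ in
some initial segment $\I$, and of a part of one more block. By Lemma \ref{lemma:flat},
the complete blocks contribute at most
\[
2^{r+2} |H'_s(x) - H'_{s-1}(x)| + 2^{r+l+4} \eta
\leq 2^{r+2} |H_s(x) - H_{s-1}(x)| + \delta/2 .
\]
By Lemma \ref{lemma:block}, the incomplete block contributes
$O(n^2/D) (\|E\|_A + b \|g\|_A)$, which tends to zero as $d \to \infty$. This proves
(ii).
\end{proof}

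\section{Proof of main result}

\subsection{One step of the construction}
When an enumeration of the frequencies $0, \pm 1, \pm 2, \dots$ is attached to a
function $g$, we denote by $g^{(j)}$ the sum of the first $j$ terms of its Fourier
series.

\begin{lemma}
\label{lemma:step}
Let $g, p \in A(\T)$, an enumeration for $g$, positive integers $m$ and $r$, an arc $I$
and $\delta>0$ be given. Let $\tau$ be the supremum of $|\ft g|$ outside the first $m$
frequencies. Then there are a function
\[
h = (g + pV) \, u + \varphi \in A(\T),
\]
a set $B \subset \T$, an enumeration for $h$ which agrees with the given one in the
first $m$ places, and an integer $m' \geq m$, with the following properties.
\begin{enumerate}
\item[(i)] $\varphi$ is non-negative, is supported in $I$, and
$\int \Phi(2\varphi) < \delta$.
\item[(ii)] $u \in A(\T)$, $u = 0$ on $B$, and $0 \leq u \leq a$ for a constant
$1 \leq a \leq 1 + 2^{2-r}$. Also $|V| \leq 2^r$. Outside a set of measure $2^{2-r}$
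one has $u = a$ and $V = 1$.
\item[(iii)] $\|h^{(m)} - g^{(m)}\|_A < \delta$. The first $m'$ frequencies include
$0, \pm 1, \dots, \pm r$, and $|\ft h| < \delta$ at all the later ones.
\item[(iv)] If $t \notin I$ and $m \leq j \leq m'$, then, with an absolute constant $C$,
\[
|h^{(j)}(t)| \leq C \, 2^r \Big( |g^{(m)}(t)| + \tau
+ \1_B(t) \sup_{i \geq m} |g^{(i)}(t)| \Big) + \delta .
\]
\item[(v)] If $t \notin I \cup B$, then $|h^{(m')}(t)| < \delta$.
\item[(vi)] If $t \notin I$ and $g(t) = p(t) = 0$, then $|h^{(j)}(t)| < \delta$ for all
$j \geq m'$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to obtain these properties with $O(\delta)$ in place of $\delta$, where
the implied constants depend only on $r$.

\smallskip
\emph{The function.} Let $M \geq 4$ be a large power of $2$. Let $\Omega_1$ consist of
the first $m$ frequencies, let $\Omega_2, \dots, \Omega_{M-2}$ be the next frequencies
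taken one at a time, and let $\Omega_{M-1}$ contain all the others. If $M$ is large
enough, then
\begin{equation}
\label{eq:lumps}
g_1 = g^{(m)}, \qquad \|g_s\|_A \leq 2\tau + \delta \quad (2 \leq s \leq M-1).
\end{equation}
We apply Lemma \ref{lemma:main} with $b = 1/(2^r - 1)$ to the single path
\[
H_s = g_1 + \dots + g_s \quad (0 \leq s \leq M-1), \qquad H_M = -bg .
\]
Note that $H_s = g^{(m+s-1)}$ for $1 \leq s \leq M-2$, and $H_{M-1} = g$. We obtain $E$
and, for large $d$, the function $\Psi$.

Choose a $C^\infty$ function $E^+ \geq 2^r |E|$, supported in $I$. Choose a second
subgroup $W' \subset \F$ of order $2^r$, with $W \cap W' = \{0\}$, and let $P'$ be the
corresponding function \eqref{eq:def-p}. On $\T \times \T^n$ put
\[
u = U \big(1 - b(P-1)\big), \qquad V = 1 - P', \qquad \varphi = E \psi + E^+ \psi_0 .
\]
Then $u = 0$ where $P \neq 0$, and $u = (1+b)U$ where $P = 0$. Also $\varphi \geq 0$.
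Consider the function
\begin{equation}
\label{eq:total}
(g + pV)u + \varphi = gU + \Psi + \Theta, \qquad \Theta = pVu + E^+ \psi_0 .
\end{equation}
The product $V(1 - b(P-1))$ is a combination of the functions $\chi(w(z_0 + z_1 z_2))$,
$w \notin W$, with coefficients bounded by $1$. Hence, by \eqref{eq:bent},
\begin{equation}
\label{eq:theta}
\Theta(x,y) = \frac1D \sum_{\alpha \notin \A} \Theta_\alpha(x) X_\alpha(y),
\end{equation}
where each $\Theta_\alpha$ is either $E^+$, or $p$ times a constant in $[-1,1]$.

\smallskip
\emph{The ordering.} We start from the ordering given by Lemma \ref{lemma:main}. For
$1 \leq s \leq M-1$ we insert the block $\Omega_s \times C_0$ just before the $s$-th
step. After the $M$-th step we append the blocks $\Z \times C_\alpha$ with
$\alpha \notin \A$, $\alpha \neq 0$. This orders the whole of $\Z \times \Z^n$. We let
the ordering start with $\Omega_1 \times \{0\}$, taken in the given order.

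Let us estimate the partial sums of \eqref{eq:total} for $x \notin I$ and large $d$.
The term $\alpha = 0$ in \eqref{eq:theta} changes any of them by at most
$5\|E^+\|_A / D$, so it may be ignored. Then the block $\Omega_s \times C_0$ carries the
function $g_s U$. By Lemma \ref{lemma:main}(i), the sum at the end of the $s$-th step is
\begin{equation}
\label{eq:checkpoint}
H_s U + H_s U (P-1) + O(\delta) = H_s \, U P + O(\delta), \quad 0 \leq s \leq M-1.
\end{equation}

Consider a partial sum which includes $\Omega_1 \times \{0\}$ and ends in the block
$\Omega_s \times C_0$ or in the $s$-th step, where $s \leq M-1$. By Lemma
\ref{lemma:block}, Lemma \ref{lemma:main}(ii) and \eqref{eq:lumps}, it differs from
$H_{s-1} U P$ by at most
\begin{equation}
\label{eq:between}
C \, 2^r \big( |g^{(m)}(x)| + \tau \big) + O(\delta).
\end{equation}
Here Lemma \ref{lemma:block}(ii) is used for $s = 1$, and Lemma \ref{lemma:block}(i)
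for $s \geq 2$.

Now suppose that $g(x) = p(x) = 0$. Then $H_{M-1}(x) = H_M(x) = 0$, so the partial sums
are $O(\delta)$ from the end of step $M-1$ to the end of step $M$. Each complete
appended block vanishes at $x$, and an incomplete one is
$O(n^2/D)(\|E^+\|_A + \|p\|_A)$. So at such a point \emph{all} the partial sums which
include step $M-1$ are $O(\delta)$.

Finally, by \eqref{eq:psi} and \eqref{eq:theta}, all the Fourier coefficients which
come after step $M-1$ tend to zero uniformly as $d \to \infty$. The coefficient at
$(k,0)$ is $\ft g(k) + \ft{E^+}(k)/D$.

\smallskip
\emph{Return to the circle.} Fix a large $d$. For the function \eqref{eq:total} choose
a set $\B$ as in Lemma \ref{lemma:transfer}, which contains $\Omega_1 \times \{0\}$ and
$[-r,r] \times \{0\}$, and then take $N$ large. Let $h$ be the restriction of
\eqref{eq:total} to the curve $(t, y(t))$. We restrict $u$, $V$ and $\varphi$ in the
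same way, and put $B = \{t : P(y(t)) \neq 0\}$. Enumerate first the set $\iota(\B)$, in
the order induced from $\B$, and then the remaining integers. Let $m'$ be the number of
pairs in $\B$ which precede the $M$-th step.

Property (i) follows from \eqref{eq:small}, and (ii) from Lemma
\ref{lemma:transfer}(iii). By Lemma \ref{lemma:transfer}(i), the estimates above pass
to $h$ with an additional error $\delta$. Those on the coefficients give (iii).
Relations \eqref{eq:between} and \eqref{eq:checkpoint} give (iv) and (v), since
$UP \leq 2^{r+1} \1_B$. The estimate at the zeros of $g$ and $p$ gives (vi).
\end{proof}

\subsection{Successive approximations}
We turn to Theorem \ref{thm:zero}. By Lusin's theorem we may assume that $F$ is
continuous, and that it is strictly positive if it was so originally. Choose disjoint
arcs $I_k$ tending to the point $0$, and put $r_k = r_0 + k$ and $\delta_k = 4^{-r_k}$.
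We take $r_0$ large and the arcs short, so that
\[
\sum_{k \geq 1} \big( 2^{2 - r_k} + |I_k| \big) < \eps .
\]
Choose trigonometric polynomials $F_k$, $k \geq 0$, which tend to $F$ uniformly and so
fast that $\sum 2^{r_k} \|F_k - F_{k-1}\|_\infty$ is finite. If $F>0$, we make this sum
smaller than $\min F_0$.

Start with $f_0 = F_0$, the natural enumeration, and $m_0 = 1$. At the $k$-th stage
apply Lemma \ref{lemma:step} with
\[
g = f_{k-1}, \qquad p = p_k := (F_k - F_{k-1}) \, u_1 \cdots u_{k-1}, \qquad m = m_{k-1},
\]
and with $r_k$, $I_k$, $\delta_k$. Denote the resulting $h$ and $m'$ by $f_k$ and
$m_k$, and give the index $k$ to the other objects. By induction,
\[
f_k = \Big( F_0 + \sum_{i \leq k} (F_i - F_{i-1}) V_i \Big) u_1 \cdots u_k
+ \sum_{i \leq k} \varphi_i \, u_{i+1} \cdots u_k .
\]
The expression in the large brackets is bounded by a constant $C_1$, and it is positive
if $F>0$. Put $a = \prod a_k < \infty$. Then $|f_k| \leq a(C_1 + \sum \varphi_i)$, which
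is an integrable function. For almost every $t$ we have $u_k(t) = a_k$ and
$\varphi_k(t) = 0$ for all large $k$. Hence $f_k$ converges almost everywhere, and in
$L^1$, to a limit $f_\infty$.

Define $f = f_\infty / a$. By (i) and (ii), $f = F$ outside a set of measure less than
$\eps$, and $f \geq 0$ if $F>0$. We have $|f| \leq C_1 + \sum \varphi_i$, so $f$ is
bounded outside any neighbourhood of $0$. As the $\varphi_i$ have disjoint supports,
\[
\int \Phi(|f|) \leq \Phi(2C_1) + \sum_i \int \Phi(2\varphi_i) < \infty .
\]

\subsection{Conclusion of the proof}
The first $m_k$ places of the enumeration do not change after the $k$-th stage, and
they contain all the frequencies up to $r_k$. So in the limit we obtain an enumeration
of all the frequencies. By (iii),
\[
\|f_\infty^{(j)} - f_k^{(j)}\|_\infty \leq \sum_{i>k} \delta_i \quad (j \leq m_k).
\]
It remains to prove that for every $t$,
\begin{equation}
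\label{eq:goal}
\max_{m_{k-1} \leq j \leq m_k} |f_k^{(j)}(t)| \to 0 \quad (k \to \infty).
\end{equation}

Fix $t$. The arcs are disjoint, so there is $k_0$ such that $t \notin I_k$ for all
$k \geq k_0$. For $k>k_0$, properties (iii) and (iv) bound the left side of
\eqref{eq:goal} by
\begin{equation}
\label{eq:bound}
C \, 2^{r_k} \Big( |f_{k-1}^{(m_{k-1})}(t)| + \delta_{k-1}
+ \1_{B_k}(t) \sup_{i \geq m_{k-1}} |f_{k-1}^{(i)}(t)| \Big) + \delta_k .
\end{equation}

Suppose first that $t \notin B_k$ for all $k \geq k_0$. Then the third term in the
brackets vanishes, and by (v) the first one is less than $\delta_{k-1}$.

Otherwise $t \in B_{k_1}$ for some $k_1 \geq k_0$, and so $u_{k_1}(t) = 0$. It follows
that $f_k(t) = p_{k+1}(t) = 0$ for all $k \geq k_1$. By (vi), applied at stage $k-1$,
the first and third terms are at most $\delta_{k-1}$ for $k \geq k_1 + 2$.

In both cases \eqref{eq:bound} is eventually at most
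$3C \, 2^{r_k} \delta_{k-1} + \delta_k$, which tends to zero. This establishes
\eqref{eq:goal}, and Theorem \ref{thm:zero} is proved. \qed

\section{The universal series}

\subsection{}
For Theorem \ref{thm:universal} we use Lemma \ref{lemma:main} with $b=0$ and with
several paths. Put $\beta(\xi) = \max\{0, 1 - |1-\xi|\}$.

\begin{lemma}
\label{lemma:tent}
Let continuous functions $h_1, \dots, h_J$, an arc $I$, a finite set
$\Lambda^0 \subset \Z$ and $\delta>0$ be given. Then there are a function
$\varphi \in A(\T)$ supported in $I$, an open set $B$, and a non-empty finite set
$\Lambda$ disjoint from $\Lambda^0$, such that
\[
\int \Phi(|\varphi|) < \delta, \qquad |B| < \delta, \qquad
\|\varphi - S_\Lambda \varphi\|_A < \delta,
\]
and the following holds. For each $j$ one can enumerate $\Lambda$, and assign to its
elements non-decreasing times in $[0,2]$, so that
\[
|S_{\Lambda'} \varphi(t) - \beta(\xi) h_j(t)| < \delta .
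\]
Here $\xi \in [0,2]$ is arbitrary, $\Lambda'$ is any initial segment which contains all
the frequencies with time $<\xi$ and none with time $>\xi$, and $t \notin I$ is any
point such that $t \notin B$ or $h_j(t) = 0$.
\end{lemma}

\begin{proof}
Choose $r$ with $2^{-r} < \delta/2$, and then a small $\eps>0$. By \eqref{eq:runge}
there are polynomials $g_j$ with disjoint spectra, such that $|g_j - h_j| < \eps$
outside $I$. Put $g = \sum g_j$, and choose a partition $\{\Omega_j\}$ with
$S_{\Omega_j} g = g_j$. Let $M$ be a power of $2$ such that
$2\|g_j\|_\infty / M < \eps$ for all $j$. Apply Lemma \ref{lemma:main}, with $b=0$ and
with $\eps$ in place of $\delta$, to the $J$ paths
\[
H_s = -\beta(2s/M) \, g_j .
\]

Fix a large $d$. For $\Psi = E\psi$ choose a non-empty finite set
$\B \subset \Z \times \bigcup_{\alpha \in \A} C_\alpha$ with
$\|\Psi - S_\B \Psi\|_A < \eps$. Take $N$ large, and put $\varphi(t) = \Psi(t, y(t))$
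and $\Lambda = \iota(\B)$. The set $\B$ does not meet $\Z \times \{0\}$, so $\Lambda$
avoids $\Lambda^0$ when $N$ is large. Let $B$ be an open set of measure less than
$\delta$, outside which $P(y(t)) = 0$ and $U(y(t)) = c_n^n$. It exists by Lemma
\ref{lemma:transfer}(iii). The two estimates for $\varphi$ follow from \eqref{eq:small}
and Lemma \ref{lemma:transfer}(i).

Given $j$, order $\Lambda$ according to the $j$-th path, and assign the time $2s/M$ to
the frequencies of the $s$-th step. Put $s = \max\{1, \lceil M\xi/2 \rceil\}$. Then
$\Lambda'$ corresponds to the first $s-1$ steps together with an initial segment of the
$s$-th one. By Lemmas \ref{lemma:main} and \ref{lemma:transfer}, for $t \notin I$,
\[
S_{\Lambda'} \varphi(t) = \beta(\xi) \, h_j(t) \, U(y(t)) \big(1 - P(y(t))\big)
+ O(2^r \eps),
\]
with an absolute implied constant. The main term vanishes if $h_j(t) = 0$, and equals
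$c_n^n \beta(\xi) h_j(t)$ if $t \notin B$. Since $c_n^n \to 1$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:universal}}
Let $h_1 = 0, h_2, h_3, \dots$ be all the continuous piecewise linear functions with
nodes at rational multiples of $2\pi$ and rational values at the nodes. Choose disjoint
arcs $I_k$ tending to $0$. At the $k$-th stage apply Lemma \ref{lemma:tent} to
$h_1, \dots, h_k$, with $I = I_k$, $\delta = 2^{-k}$ and
$\Lambda^0 = \Lambda_1 \cup \dots \cup \Lambda_{k-1}$. We obtain $\varphi_k$, $B_k$ and
$\Lambda_k$. Define
\[
f = \sum_{k \geq 1} \varphi_k, \qquad K_m = \T \setminus \bigcup_{k \geq m} B_k, \qquad
G = \sum_{k \geq 1} (\varphi_k - S_{\Lambda_k} \varphi_k).
\]
The function $f$ belongs to $\Phi(L)$, is of the first Baire class, and is continuous
on $\T \setminus \{0\}$. Also $|K_m| \to 1$ and $G \in A(\T)$. The Fourier series of
$f$ is the sum of that of $G$ and of the series
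\begin{equation}
\label{eq:sparse}
\sum_{k \geq 1} S_{\Lambda_k} \varphi_k .
\end{equation}

Let $F$ be a function of the first Baire class which equals $f$ outside $K_m$, and put
$h = F - f$. Then $h$ is a pointwise limit of continuous functions. Multiplying them by
cut-off functions equal to $1$ on $K_m$, we may assume that they are supported in
shrinking neighbourhoods of $K_m$. We then approximate them by members of the sequence
$\{h_j\}$, and repeat terms when necessary. This gives indices $j(k) \leq k$ such that
$h_{j(k)} \to h$ everywhere, and such that for each $t \notin K_m$ we have
$h_{j(k)}(t) = 0$ for all large $k$.

Enumerate $\Lambda_k$ as in Lemma \ref{lemma:tent}, with $j = j(k)$, and add $k$ to all
its times. Arrange $\bigcup \Lambda_k$ in a sequence according to the times, keeping
the order inside each $\Lambda_k$. Consider a partial sum of \eqref{eq:sparse} whose
last term has time $\xi$. It contains the whole of $\Lambda_k$ if $k < \xi - 2$, and no
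part of it if $k > \xi$. There are at most three other values of $k$.

Fix a point $t$. For all large $k$ we have $t \notin I_k$, and either $t \notin B_k$ or
$h_{j(k)}(t) = 0$. So Lemma \ref{lemma:tent} applies to those three values, and as
$\xi \to \infty$ the partial sum equals
\[
\sum_{k < \xi - 2} S_{\Lambda_k} \varphi_k(t)
+ \sum_{k} \beta(\xi - k) \, h_{j(k)}(t) + o(1).
\]
The first sum tends to $f(t) - G(t)$. The integer translates of $\beta$ form a
partition of unity, so the second sum tends to $h(t)$.

Finally, insert the frequencies outside $\bigcup \Lambda_k$ into our sequence, one
after each term. This does not affect \eqref{eq:sparse}, while the series of $G$
converges to $G$ in any order. The resulting rearrangement of the Fourier series of $f$
converges to $f(t) + h(t) = F(t)$ at every point $t$. \qed

\end{document}
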